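\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\One{\mathbf{1}}
\newcommand\Id{\mathrm{Id}}
\newcommand\fA{\mathfrak{A}}
\newcommand\fD{\mathfrak{D}}
\newcommand\fF{\mathfrak{F}}
\newcommand\fG{\mathfrak{G}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cI{\mathcal{I}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cO{\mathcal{O}}

\begin{document}

\title[Zygmund's conjecture]{Zygmund's conjecture for boxes with one dependent side or with two parameters}
\author{Claude}
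\date{Autonomous unpublished manuscript}

\begin{abstract}
Zygmund conjectured that boxes in $\R^d$ whose sides are increasing functions of $k$ parameters differentiate $L(\log L)^{k-1}$. C\'ordoba proved this for the sides $s,t,\varphi(s,t)$ in $\R^3$, and Soria showed that some restriction on the functions is necessary. We prove the conjecture, together with the optimal distributional inequality, in every dimension in three cases: one side is an arbitrary increasing function of the others; $k=2$ and the sides are semialgebraic functions or monomials; $k=d-1$ and the sides are monomials.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Given a subset $\Sigma$ of $(0,\infty)^d$ and a locally integrable function $f$ on $\R^d$, set
$$
M_\Sigma f(x):=\sup_{R\ni x}\,\frac1{|R|}\int_R|f|,
$$
where $R$ runs over the open boxes, with sides parallel to the axes, whose vector of side lengths belongs to $\Sigma$. Write $\Phi_m(t):=t\log^m(2+t)$. We say that a maximal operator $M$ is \emph{of type $\Phi_m$} if there is a constant $C$ such that
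\begin{equation}\label{f:type}
\big|\{Mf>\alpha\}\big|\le C\int_{\R^d}\Phi_m\big(|f|/\alpha\big)
\end{equation}
for all $f$ and all $\alpha>0$. If $M_\Sigma$ is of type $\Phi_m$, then approximation by continuous functions shows that the corresponding boxes differentiate the integral of every function that is locally in $L(\log L)^m$.

In this paper $\Sigma$ is the range of a map $(\varphi_1,\dots,\varphi_d)\colon(0,\infty)^k\to(0,\infty)^d$ whose components are nondecreasing in each variable. The strong maximal theorem \cite{JMZ,CF} says that $M_\Sigma$ is always of type $\Phi_{d-1}$. A.~Zygmund conjectured that what matters is the number of parameters, rather than the dimension, so that $M_\Sigma$ should be of type $\Phi_{k-1}$. This is classical for $k=1$, and Zygmund \cite{Z} treated boxes whose sides take at most $k$ different values. A.~C\'ordoba \cite{C} proved the conjecture for the boxes in $\R^3$ with sides $s$, $t$ and $\varphi(s,t)$.

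F.~Soria \cite{S} then found a counterexample with $k=2$ and $d=3$, and further counterexamples are due to G.~Rey \cite{R}. What remains of the problem is to decide for which functions the conjecture is true. Two cases that are untouched by these counterexamples stand out. The first is the analogue of C\'ordoba's basis in $\R^d$ for $d\ge4$; see \cite{S,FP} for related positive results. The second is that of \emph{monomials} $s_1^{a_1}\cdots s_k^{a_k}$ with nonnegative real exponents, that is, of $k$-parameter groups of dilations. This is the setting of the $L^p$ theory of F.~Ricci and E.M.~Stein \cite{RS}.

Our aim is to settle the first case completely, and the second when $k=2$ or $k=d-1$. The reader may keep in mind the following three families of boxes in $\R^4$:
$$
(s,t,u,stu),\qquad (s,t,st,st^2),\qquad (s,t,su,tu).
$$
The strong maximal theorem gives $L(\log L)^3$ for each of them. We obtain the optimal classes, which are $L(\log L)^2$, $L\log L$ and $L(\log L)^2$, respectively. These are instances of the three parts of our main result.

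\begin{theorem}\label{t:main}
Suppose that $d\ge3$. The operator $M_\Sigma$ is of type $\Phi_{k-1}$ in each of the following cases:
\begin{enumerate}
\item[(i)] $k=d-1$, $\varphi_i(s)=s_i$ for $i<d$, and $\varphi_d$ is any function that is nondecreasing in each variable;
\item[(ii)] $k=2$, and the $\varphi_i$ are either all monomials, or all semialgebraic and nondecreasing in each variable;
\item[(iii)] $k=d-1$, and the $\varphi_i$ are monomials.
\end{enumerate}
\end{theorem}

The function $\Phi_{k-1}$ cannot be improved in case (i), nor for monomials whose matrix of exponents has rank $k$: see Remark~\ref{r:optimal}. By (ii), no two-parameter counterexample can be built from finitely many pieces of algebraic functions, whatever the dimension. The theorem also completes the proof of the conjecture for monomials in $\R^4$. We do not settle the case of monomials with $3\le k\le d-2$.

Part of our argument resembles the proof by N.~Chalmoukis, S.~Meda, E.~Papageorgiou and F.~Santagati \cite{CMPS} of an $L\log L$ estimate for half balls on Damek--Ricci spaces, which builds on the method of C\'ordoba and R.~Fefferman \cite{CF}. Those authors pass to maximal cylinders, whose bottom slices are disjoint and carry a fixed share of the measure. The cylinders through a point are then told apart by a single height. This forces their overlapping number to be exponentially integrable, and Young's inequality concludes the argument.

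Our proof of (i) has a similar outline. The horizontal sections of suitably selected maximal boxes have disjoint subsets of comparable measure. The shapes of the sections through a point lie on a staircase in $\Z^{d-1}$, so they are told apart by $d-2$ heights. The new task is to show that each height costs just one logarithm, although the staircase varies from point to point. This is done in Proposition~\ref{p:strong}, by means of a cancellation identity and a convexity inequality. For (ii) we construct a single averaged height from the entropy of $f$. It is monotone, its total variation is controlled by $\int\Phi_1(f)$, and it controls the level sets of the maximal function. In (ii) and (iii) we estimate these level sets directly, without selecting boxes.

Some ingredients have precedents. The selection and the passage to sections come from \cite{CF,C}. As far as we recall, the overlap of sparse families of incomparable dyadic rectangles, and its bearing on (i), have also been considered by Rey; we claim no priority for that reduction. We know of no earlier proof of (i) for $d\ge4$, although we cannot exclude very recent independent work. Theorem~\ref{t:variant} below is strictly more general than (i). Lemma~\ref{l:truncation} is a familiar device in multiparameter martingale theory (compare \cite{B}), and Lemma~\ref{l:convex} is a Bellman function argument. Lemma~\ref{l:words} is a version of the relation between strongly separated sets and wiring diagrams \cite{LZ}. The averaged height was suggested by the convex chain arguments for levels in line arrangements \cite{D}.

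Section~\ref{s:sets} translates the hypotheses of Theorem~\ref{t:main} into conditions on signs, and reduces the problem to dyadic boxes. Section~\ref{s:haar} contains the analytic tools. Parts (i) and (ii) are proved in Sections~\ref{s:one} and~\ref{s:two}. Section~\ref{s:variant} deals with a variant of C\'ordoba's condition, which gives (iii).

The letters $c$ and $C$ stand for positive constants that may change at each occurrence. From Section~\ref{s:haar} on they depend only on $d$.

\section{Sign conditions and reduction of the problem}\label{s:sets}

\begin{definition}
Suppose that $\Sigma\subset\R^d$, and that $P$ is a nonempty proper subset of $\{1,\dots,d\}$. We consider the following conditions:
\begin{enumerate}
\item[$(A_P)$] there are no $x,y$ in $\Sigma$ such that $x_i>y_i$ for all $i\in P$ and $x_j<y_j$ for all $j\notin P$;
\item[$(B)$] there are no $x,y$ in $\Sigma$ and $i<j<l$ such that $x_i>y_i$, $x_j<y_j$ and $x_l>y_l$.
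\end{enumerate}
\end{definition}

Thus $(B)$ says that the nonzero coordinates of $x-y$ change sign at most once. In case (i) of Theorem~\ref{t:main}, the set $\Sigma$ clearly satisfies $(A_P)$ with $P=\{1,\dots,d-1\}$.

\begin{proposition}\label{p:monomials}
Suppose that the $\varphi_i$ are monomials. If $k=2$, then $\Sigma$ satisfies $(B)$ after a permutation of the coordinates. If $k=d-1$, then $\Sigma$ satisfies $(A_P)$ for some $P$.
\end{proposition}

\begin{proof}
Denote by $a_i\in[0,\infty)^k$ the vector of exponents of $\varphi_i$. Given $x,y$ in $\Sigma$, there is $z$ in $\R^k$ such that $\log(x_i/y_i)=a_i\cdot z$ for all $i$.

If $k=2$, order the nonzero vectors $a_i$ by their angle; the zero vectors play no role. If $i<j<l$, then $a_j$ is a nonnegative combination of $a_i$ and $a_l$, and $(B)$ follows.

Suppose that $k=d-1$. If some $a_i$ vanishes, then every $(A_P)$ holds. Otherwise a nontrivial relation $\sum c_ia_i=0$ has coefficients of both signs. Since $\sum c_i\log(x_i/y_i)=0$, we may take $P=\{i:c_i>0\}$.
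\end{proof}

We need some standard facts about semialgebraic sets \cite{BCR}. Call a semialgebraic subset of the plane \emph{small} if its dimension is at most one.
\begin{itemize}
\item Semialgebraic sets have finitely many components. A semialgebraic function of two variables is analytic off a closed small set.
\item A small set is a finite union of points and arcs, which may be chosen so that finitely many given semialgebraic functions are monotone along each arc.
\item If a semialgebraic map has discrete fibres, then it preserves dimension, and its domain splits into finitely many semialgebraic sets on which it is injective.
\item Up to a small set, a semialgebraic subset of the plane is a finite union of \emph{cells} $\{a<x<b,\ \gamma_1(x)<y<\gamma_2(x)\}$, where each $\gamma_i$ is either infinite, or continuous and monotone.
\end{itemize}

\begin{proposition}\label{p:semialgebraic}
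Suppose that $k=2$ and that the $\varphi_i$ are semialgebraic and nondecreasing in each variable. After multiplying the $\varphi_i$ by functions with values in $[1,C]$, we can write $\Sigma$ as a finite union of sets, each of which satisfies $(B)$ after a permutation of the coordinates.
\end{proposition}

\begin{proof}
We may discard small sets of parameters. Indeed, along an arc on which all the $\varphi_i$ are monotone, $(B)$ holds if we list the nondecreasing ones first.

Thus we consider finitely many connected open sets on which the $\varphi_i$ are analytic, and fix a point in each. Multiply $\varphi_i$ by $\kappa(s)^{a_i}\kappa(t)^{b_i}$, where $\kappa(s):=(1+2s)/(1+s)$ and $a_i,b_i$ are positive integers. The new gradients have positive entries. For $i\ne j$, the Jacobian of $(\log\varphi_i,\log\varphi_j)$ at a fixed point is a polynomial in the exponents, whose leading part is a nonzero multiple of $a_ib_j-a_jb_i$. Choose the exponents so that none of these polynomials vanishes. By analyticity, the gradients are then pairwise nonparallel off a small set. Hence it suffices to consider an open semialgebraic set $W$ on which, after a permutation, the angles of $\nabla\varphi_1,\dots,\nabla\varphi_d$ are strictly increasing.

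Fix $i<j<l$. The map $\Theta:=(\varphi_i,\varphi_l)$ is a local diffeomorphism on $W$. Therefore, up to a small set, $W$ is a finite union of open sets that $\Theta$ maps diffeomorphically onto cells. On each cell the function $\varphi_j\circ\Theta^{-1}$ has positive partial derivatives, because $\nabla\varphi_j$ is a positive combination of $\nabla\varphi_i$ and $\nabla\varphi_l$.

Two points $p,q$ of a cell with $p_1\le q_1$ and $p_2\le q_2$ are joined within the cell by a path along which neither coordinate decreases. If $\gamma_1$ is nonincreasing or infinite, move right and then up. If $\gamma_2$ is nonincreasing or infinite, move up and then right. Otherwise follow the graph of $(\gamma_1+\gamma_2)/2$, with its values truncated to $[p_2,q_2]$, and add two vertical segments. Consequently $\varphi_j\circ\Theta^{-1}(p)\le\varphi_j\circ\Theta^{-1}(q)$, which is $(B)$ for the triple $i,j,l$. It remains to take a common refinement over all triples.
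\end{proof}

\begin{remark}\label{r:optimal}
Suppose that $k$ of the sides, say the first $k$, take all values in $(0,\infty)^k$. Let $f_T$ be the indicator of $[0,1]^k\times[-T,T]^{d-k}$. By Fatou's lemma, for small $\alpha$
$$
\liminf_{T\to\infty}\frac{|\{M_\Sigma f_T>\alpha\}|}{(2T)^{d-k}}
\ge\Big|\Big\{y\in(1,\infty)^k:\prod_i y_i<\frac1\alpha\Big\}\Big|
\ge c\,\Phi_{k-1}(1/\alpha).
$$
Hence in \eqref{f:type} we cannot replace $\Phi_{k-1}$ by a Young function that is $o(\Phi_{k-1})$ at infinity.
\end{remark}

\subsection{Reduction to dyadic boxes}
Fix a dyadic grid on each axis. The intervals of \emph{generation} $t$ have length $2^{-t}$, and the generation of a dyadic box is the vector of the generations of its sides. Denote by $E^i_t$ the operator that averages in the variable $x_i$ over the intervals of generation $t$. Set $E^i_{+\infty}:=\Id$, $E^i_{-\infty}:=0$ and $\Delta^i_t:=E^i_{t+1}-E^i_t$. For a set $I$ of indices and $\xi$ in $\Z^I$, put
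$$
E^I_\xi:=\prod_{i\in I}E^i_{\xi_i},\qquad \Delta^I_\xi:=\prod_{i\in I}\Delta^i_{\xi_i}.
$$
We omit $I$ when it consists of all the indices, and we ignore the coordinates of a subscript that lie outside $I$. For fixed $I$, the $\Delta^I_\xi$ are mutually orthogonal projections on $L^2$ whose sum is $\Id$. Moreover $E^i_t=\sum_{t'<t}\Delta^i_{t'}$. By Doob's inequality, the operator $M^ig:=\sup_tE^i_t|g|$ has norm at most $2$ on $L^2$.

For $\Lambda\subset\Z^d$ write $N_\Lambda f:=\sup_{\lambda\in\Lambda}E_\lambda|f|$. A \emph{step function} is a finite linear combination of indicators of dyadic boxes.

\begin{proposition}\label{p:reduction}
Fix one of the conditions $(A_P)$ and $(B)$. Suppose that there is a constant $C$ such that, for every choice of the grids,
\begin{equation}\label{f:dyadic}
\big|\{N_\Lambda f>1\}\big|\le C\int\Phi_m(f)
\end{equation}
for all finite $\Lambda\subset\Z^d$ satisfying that condition and all step functions $f\ge0$. Then $M_\Sigma$ is of type $\Phi_m$ for every $\Sigma\subset(0,\infty)^d$ satisfying the same condition.
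\end{proposition}

\begin{proof}
Since $\Phi_m$ is convex, replacing $f$ by $E_{(K,\dots,K)}f$ with $K$ large extends \eqref{f:dyadic} to bounded functions with compact support. By monotone convergence and homogeneity, $N_\Lambda$ is of type $\Phi_m$, also when $\Lambda$ is infinite.

Consider the three grids $\{2^{-t}([0,1)+j+(-1)^tr/3):j,t\in\Z\}$, where $r=0,1,2$. For $\ell>0$ define the integer $t(\ell)$ by $3\ell<2^{-t(\ell)}\le6\ell$. An interval of length $\ell$ contains at most one endpoint of generation $t(\ell)$ of these grids, so it lies in an interval of that generation in one of them. Let $\Lambda$ be the image of $\Sigma$ under the map that applies $t(\cdot)$ to each coordinate. Since $t(\cdot)$ is nonincreasing, $\Lambda$ inherits the condition. Finally, $M_\Sigma f$ is at most $6^d$ times the maximum of $N_\Lambda f$ over the $3^d$ choices of grids, and $\Phi_m(6^dt)\le C\Phi_m(t)$.
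\end{proof}

Thus it suffices to prove \eqref{f:dyadic} with $m=d-2$ under $(A_P)$, and with $m=1$ under $(B)$.

\section{Haar systems and weighted square sums}\label{s:haar}

\begin{definition}
A \emph{Haar system} in the variables $I$ is a family of pairs of functions $(h_\xi,u_\xi)$, $\xi\in\Z^I$, such that
$$
h_\xi=\Delta^I_\xi h_\xi,\qquad \sum_\xi\|h_\xi\|_2^2<\infty,\qquad 0\le u_\xi=E^I_\xi u_\xi.
$$
We set $h^*:=\sup_{\cO}\big|\sum_{\xi\in\cO}h_\xi\big|$, where $\cO$ runs over all products of sets of the form $\Z$, $\{t<a\}$ or $\{t\ge a\}$.
\end{definition}

\begin{lemma}\label{l:truncation}
Consider at most $C$ Haar systems, and nonnegative functions $N$ and $N_0$. Suppose that, almost everywhere, $u_\xi\le N$ for every system and every $\xi$, and $N\le N_0+C\sum h^*$, where the sum is over the systems. Then for every $\alpha>0$
$$
\big|\{\alpha<N\le2\alpha\}\big|\le\big|\{N_0>\alpha/2\}\big|
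+\frac{C}{\alpha^2}\sum\sum_\xi\int_{\{u_\xi\le2\alpha\}}h_\xi^2 .
$$
\end{lemma}

\begin{proof}
The sum over $\cO$ is obtained by applying to $h:=\sum_\xi h_\xi$, in each variable of $I$, one of the operators $\Id$, $E^i_a$ and $\Id-E^i_a$. Hence $h^*\le\prod_{i\in I}(\Id+M^i)|h|$, and $\|h^*\|_2^2\le9^d\sum_\xi\|h_\xi\|_2^2$.

As a function of the variables in $I$, $u_\xi$ is constant on the boxes of generation $\xi$. Therefore replacing $h_\xi$ by $\tilde h_\xi:=\One_{\{u_\xi\le2\alpha\}}h_\xi$ gives another Haar system. On the set $\{N\le2\alpha\}$ we have $\tilde h_\xi=h_\xi$ for all $\xi$, whence $\tilde h^*=h^*$ almost everywhere on that set. Now apply Chebyshev's inequality to $\tilde h^*$.
\end{proof}

Set $C_0:=e^{2d+2}$, and define for $u\ge0$ and $a=1,\dots,d$
$$
v_{-1}(u):=(1+u)^{3/2},\qquad v_0(u):=u+\sqrt{1+u},\qquad v_a(u):=\frac{C_0+u}{\log^a(C_0+u)}.
$$

\begin{lemma}\label{l:convex}
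Suppose that $0\le a\le d$. The function $(u,g)\mapsto g^2/v_a(u)$ is convex on $[0,\infty)\times\R$. Furthermore, if $|\delta|\le u$ and $g,\gamma\in\R$, then
$$
\frac12\Big[\frac{(g+\gamma)^2}{v_a(u+\delta)}+\frac{(g-\gamma)^2}{v_a(u-\delta)}\Big]-\frac{g^2}{v_a(u)}\ge c\,\frac{\gamma^2}{v_{a-1}(u)}.
$$
\end{lemma}

\begin{proof}
For $a\ge1$ write $L:=\log(C_0+u)$, so that $L\ge2(a+1)$. Then
$$
v_a'=L^{-a}\Big(1-\frac aL\Big),\qquad v_a''=-\frac{a\,L^{-a-1}}{C_0+u}\Big(1-\frac{a+1}L\Big).
$$
Thus $v_a$ is positive, increasing and strictly concave, and so is $v_0$. Since $g^2/v$ is convex in $(v,g)$ and nonincreasing in $v$, the first assertion follows.

Notice that $v_a\le Cv_{a-1}$. This settles the case $\delta=0$, and by symmetry we may assume that $\delta>0$. Write $v:=v_a(u)$ and $v_a(u\pm\delta)=\bar v\pm\eta$. Then $v/2\le\bar v<v$. Denote by $X$ the left hand side of the required inequality. Direct calculation gives
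$$
X=g^2\,\frac{v-\bar v}{v\bar v}+\frac{\bar v}{\bar v^2-\eta^2}\Big(\gamma-\frac{g\eta}{\bar v}\Big)^2 .
$$
Consequently
$$
\gamma^2\le2\Big(\gamma-\frac{g\eta}{\bar v}\Big)^2+\frac{2g^2\eta^2}{\bar v^2}\le\Big(2v+\frac{4\eta^2}{v-\bar v}\Big)X .
$$
By concavity $\eta\le v_a(u)-v_a(u-\delta)$, and by Taylor's formula
$$
v-\bar v\ge\frac{\delta^2}4\,\min_{[u,2u]}|v_a''|.
$$
If $a\ge1$, these bounds give $\eta\le\delta L^{-a}$ and $v-\bar v\ge c\,\delta^2L^{-a-1}/(C_0+u)$. If $a=0$, they give $\eta\le3\delta/2$ and $v-\bar v\ge c\,\delta^2(1+u)^{-3/2}$. In both cases $\eta^2/(v-\bar v)\le Cv_{a-1}(u)$, as required.
\end{proof}

\begin{proposition}\label{p:weighted}
Suppose that $f\ge0$, $w\ge0$ and $g$ are real step functions. The following hold:
\begin{enumerate}
\item[(i)] if $0\le a\le d$, $j\ne l$, and $\tau\colon\Z\to\Z\cup\{\pm\infty\}$ is nondecreasing, then
$$
\sum_{t\in\Z}\int\frac{(\Delta^j_tE^l_{\tau(t)}g)^2}{v_{a-1}(E^j_tE^l_{\tau(t)}w)}\le C\int\frac{g^2}{v_a(w)};
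$$
\item[(ii)] if $J$ is a set of $m$ indices, then
$$
\sum_{\xi\in\Z^J}\int\frac{(\Delta^J_\xi f)^2}{v_0(E^J_\xi f)}\le C\int\Phi_m(f).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
For an averaging operator $T$ set $\cJ(T):=\int(Tg)^2/v_a(Tw)$. By Jensen's inequality, further averaging does not increase $\cJ$. Apply Lemma~\ref{l:convex} to the two halves of each interval of generation $t$ in the variable $x_j$. We find that the $t$-th term in (i) is at most
$$
C\big[\cJ(E^j_{t+1}E^l_{\tau(t)})-\cJ(E^j_tE^l_{\tau(t)})\big]
\le C\big[\cJ(E^j_{t+1}E^l_{\tau(t+1)})-\cJ(E^j_tE^l_{\tau(t)})\big].
$$
The sum telescopes, and $0\le\cJ(T)\le\cJ(\Id)$. This proves (i).

To prove (ii), start with $g=w=f$, and apply (i) with $\tau\equiv+\infty$ in each variable of $J$ in turn, taking $a=m,m-1,\dots,1$. Then observe that $f^2/v_m(f)\le C\Phi_m(f)$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}~(i)}\label{s:one}

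\subsection{Main estimate}
The \emph{overlapping number} of a finite family of sets is the sum of their indicators. The following covering theorem requires no invariance under translations.

\begin{theorem}\label{t:covering}
Suppose that $d\ge3$ and that $\fF$ is a finite family of dyadic boxes in $\R^d$ with the following property: if $R_1,R_2\in\fF$ intersect, and each of the first $d-1$ sides of $R_1$ is strictly shorter than the corresponding side of $R_2$, then $R_1\subset R_2$. Then $\fF$ has a subfamily whose union $G$ and overlapping number $\Omega$ satisfy
$$
\Big|\bigcup_{R\in\fF}R\Big|\le C|G|
\qquad\text{and}\qquad
\big|\{\Omega\ge j\}\big|\le3|G|\exp\big(-cj^{1/(d-2)}\big)
$$
for every positive integer $j$.
\end{theorem}

The proof rests on two propositions about the sections of the selected boxes, which lie in $\R^n$ with $n=d-1\ge2$.

\subsection{Overlapping properties}
For a dyadic box $R$, denote by $\widehat R$ the product of the parents of its sides. A family $\fA$ of dyadic boxes is \emph{thin} if there are no $R_1,R_2$ in $\fA$ with $\widehat R_1\subset R_2$. In particular, a family in which no box contains another is thin.

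\begin{proposition}\label{p:strong}
Suppose that $\fA$ is a finite thin family in $\R^n$ and that $f\ge0$ is a step function. Set $N_\fA f:=\max_{R\in\fA}\One_R\,|R|^{-1}\int_Rf$. Then
$$
\int_{\{N_\fA f>1\}}N_\fA f\le C\int\Phi_{n-1}(f).
$$
\end{proposition}

\begin{proof}
Denote by $\fD$ the family of all dyadic boxes that are contained in some member of $\fA$, and set $\partial\fD:=\{R\in\fD:\widehat R\notin\fD\}$. Since $\fA$ is thin, $\fA\subset\partial\fD$. Write $I_l:=\{1,\dots,n\}\setminus\{l\}$, and define
$$
N:=\max\Big(\sup_{R\in\partial\fD}\frac{\One_R}{|R|}\int_Rf,\ \sup_{l,\xi}E^{I_l}_\xi f\Big).
$$
This function is bounded, and $N_\fA f\le N$.

For a box $Q$ of generation $\zeta$ put $f_Q:=\One_Q\Delta_\zeta f$. These functions are orthogonal, and their sum is $f$. Set
$$
F:=\sum_{Q\notin\fD}f_Q .
$$
Suppose that $R\in\partial\fD$ has generation $\lambda$. On $R$, the operator $E_\lambda$ retains exactly the terms $f_Q$ with $Q\supset\widehat R$, and none of these boxes is in $\fD$. On $R$, the operator $\prod_i(\Id-E^i_{\lambda_i})$ retains exactly the terms with $Q\subset R$, and all these boxes are in $\fD$. Thus
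$$
E_\lambda f=E_\lambda F\qquad\text{and}\qquad\prod_{i=1}^n(\Id-E^i_{\lambda_i})F=0\qquad\text{on }R.
$$
By expanding the product we obtain
\begin{equation}\label{f:lower}
E_\lambda f\le\sum_{J\subsetneq\{1,\dots,n\}}|E^J_\lambda F|\qquad\text{on }R.
\end{equation}
Each term on the right involves at most $n-1$ coordinates of $\lambda$.

Fix $l$, write $I$ for $I_l$, and consider a dyadic box $S$ of generation $\xi$ in the variables $I$. The dyadic intervals $U$ in the variable $x_l$ for which $S\times U\in\fD$ are the dyadic subintervals of finitely many disjoint maximal ones, $U_1,\dots,U_r$ say. By maximality, each $S\times U_s$ belongs to $\partial\fD$. Denote by $T_S$ the operator that averages in $x_l$ over each $U_s$, and acts as the identity elsewhere. By the definition of $F$,
$$
h_\xi:=\Delta^I_\xi F=T_S\Delta^I_\xi f\qquad\text{on }S\times\R.
$$
Define $u_\xi:=T_SE^I_\xi f$ on $S\times\R$. Every value of $u_\xi$ is either the average of $f$ over a box of $\partial\fD$ containing the point, or the value of $E^I_\xi f$ there. Hence $u_\xi\le N$.

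For each $l$ we now have two Haar systems, namely $(h_\xi,u_\xi)$ and $(\Delta^I_\xi f,E^I_\xi f)$. By \eqref{f:lower}, these $2n$ systems satisfy the hypotheses of Lemma~\ref{l:truncation} with $N_0=0$. Jensen's inequality for $T_S$ and Proposition~\ref{p:weighted}~(ii) give
$$
\sum_\xi\int\frac{h_\xi^2}{v_0(u_\xi)}\le\sum_\xi\int\frac{(\Delta^I_\xi f)^2}{v_0(E^I_\xi f)}\le C\int\Phi_{n-1}(f).
$$
Therefore, summing over all $2n$ systems,
\begin{align*}
\int_{\{N>1\}}N&\le\sum_{j\ge0}2^{j+1}\big|\{2^j<N\le2^{j+1}\}\big|
\le C\sum\sum_\xi\sum_{j\ge0}2^{-j}\int_{\{u_\xi\le2^{j+1}\}}h_\xi^2\\
&\le C\sum\sum_\xi\int\frac{h_\xi^2}{v_0(u_\xi)}\le C\int\Phi_{n-1}(f).\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{p:overlap}
Suppose that $\fA$ is a finite thin family in $\R^n$, with union $G$ and overlapping number $\Omega$. Assume that there are pairwise disjoint sets $\beta(R)\subset R$, $R\in\fA$, with $|\beta(R)|\ge|R|/2$. Then for every positive integer $j$
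$$
\big|\{\Omega\ge j\}\big|\le3|G|\exp\big(-cj^{1/(n-1)}\big).
$$
\end{proposition}

\begin{proof}
We may assume that $H:=\{\Omega\ge j\}$ is nonempty. Set $\rho:=|G|/|H|\ge1$ and $f:=\rho\One_H$. By Proposition~\ref{p:strong},
$$
j|G|\le\int\Omega f=\sum_{R\in\fA}\int_Rf\le2\sum_{R\in\fA}\int_{\beta(R)}N_\fA f
\le2|G|+C|G|\log^{n-1}(2+\rho).
$$
Hence $j\le C\log^{n-1}(3\rho)$, which is the required estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:covering}]
Keep only the boxes of $\fF$ that are maximal with respect to inclusion. Write them as $R=R'\times U_R$, where $R'\subset\R^{d-1}$, and list them so that $|U_R|$ is nonincreasing. Going through the list, select $R$ if the boxes already selected cover at most half of it. Denote by $\fG$ the selected family. Every box in the list lies in $\{M^1\cdots M^d\One_G>1/2\}$, and this set has measure at most $4^{d+1}|G|$.

If an earlier box meets $R$, then its last side contains $U_R$. Hence, for $R$ in $\fG$, the part of $R$ not covered by the earlier selected boxes has the form $\beta_R\times U_R$, where $\beta_R\subset R'$ and $|\beta_R|\ge|R'|/2$.

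Fix $z$ in $\R$, and consider the boxes $R$ in $\fG$ with $z\in U_R$. Their sets $\beta_R$ are pairwise disjoint. Their sections $R'$ are distinct, by maximality. These sections form a thin family, because $\widehat{R_1'}\subset R_2'$ would imply $R_1\subsetneq R_2$. Now apply Proposition~\ref{p:overlap}, with $n=d-1$, and integrate with respect to $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}~(i)]
Set $m:=d-2$. We prove \eqref{f:dyadic} when $\Lambda$ satisfies $(A_P)$ with $P=\{1,\dots,d-1\}$. The boxes with generation in $\Lambda$ on which the average of $f$ exceeds $1$ form a finite family, to which Theorem~\ref{t:covering} applies. Let $G$, $\Omega$ and $c$ be as in that theorem. Then
$$
|G|\le\int\Omega f\qquad\text{and}\qquad\int\Omega\exp\big(c\,\Omega^{1/m}/2\big)\le C_1|G|.
$$
For $a,b\ge0$ and $\varepsilon>0$ we have the following form of Young's inequality:
$$
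ab\le\varepsilon a\exp\big(c\,a^{1/m}/2\big)+b\,\Big(\frac2c\log^+\frac b\varepsilon\Big)^m .
$$
Indeed, the first term suffices if $b\le\varepsilon\exp(c\,a^{1/m}/2)$, and the second suffices otherwise. Take $a=\Omega$, $b=f$ and $\varepsilon=1/(2C_1)$. We obtain $|G|\le|G|/2+C\int\Phi_m(f)$. Since $|\{N_\Lambda f>1\}|\le C|G|$, the proof is complete.
\end{proof}

\section{Proof of Theorem~\ref{t:main}~(ii)}\label{s:two}

By Propositions~\ref{p:monomials}, \ref{p:semialgebraic} and~\ref{p:reduction}, it is enough to prove the following.

\begin{theorem}\label{t:two}
If a finite set $\Lambda\subset\Z^d$ satisfies $(B)$, then \eqref{f:dyadic} holds with $m=1$.
\end{theorem}

Choose an integer $K\ge1$ such that $\Lambda\subset[-K,K]^d$. A \emph{letter} is a pair of integers $b=(i,t)$ with $1\le i\le d$ and $-K\le t<K$, and we call $i$ its \emph{colour}. The letter stands for the bisection of the intervals of generation $t$ in the variable $x_i$. A \emph{word} is a list of all the letters, each taken once, in which those of any given colour appear with $t$ increasing. Every initial segment of a word has the form
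$$
S(\mu):=\{(i,t):t<\mu_i\}
$$
for a unique integer vector $\mu$ in $[-K,K]^d$. We then say that the word \emph{visits} $\mu$. The operators $E_\mu$ associated to the points visited by one word form a filtration.

Denote by $\sigma_0$ the word in which the colours are nondecreasing. A \emph{swap} replaces two adjacent letters $b\,b'$ by $b'\,b$, provided that the colour of $b$ is strictly smaller than that of $b'$. In a sequence of swaps each pair of letters is exchanged at most once.

\begin{lemma}\label{l:words}
There are words $\sigma_0,\sigma_1,\dots,\sigma_q$, each obtained from the preceding one by a swap, such that every point of $\Lambda$ is visited by one of them.
\end{lemma}

\begin{proof}
Enumerate $\Lambda$ as $\lambda^1,\lambda^2,\dots$ in decreasing lexicographic order. If $a'<a$, then the first nonzero coordinate of $\lambda^{a'}-\lambda^a$ is positive. By $(B)$, all its positive coordinates precede all its negative ones.

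At stage $a$ we bring the letters of $S(\lambda^a)$ to the front. To do so, we repeatedly exchange adjacent letters $b\,b'$ with $b\notin S(\lambda^a)$ and $b'\in S(\lambda^a)$. We must check that each exchange is a swap.

Denote by $j$ and $i$ the colours of $b$ and $b'$. They are different, because in a word the letters of one colour that belong to $S(\lambda^a)$ precede those that do not. Suppose that $j>i$. Then $b'$ precedes $b$ in $\sigma_0$, so the two letters were exchanged at some stage $a'<a$, where $b\in S(\lambda^{a'})$ and $b'\notin S(\lambda^{a'})$. It follows that $\lambda^{a'}_i<\lambda^a_i$ and $\lambda^{a'}_j>\lambda^a_j$. This is a contradiction, because $i<j$.
\end{proof}

Consider one of these swaps, exchanging $b=(i,t)$ and $b'=(j,t')$, where $i<j$. Let $S(\omega)$ be the set of the letters that precede both, so that $\omega_i=t$ and $\omega_j=t'$. With $e_1,\dots,e_d$ denoting the standard basis, define
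\begin{equation}\label{f:rhombus}
h^{ij}_{t,t'}:=\big(E_{\omega+e_i+e_j}-E_{\omega+e_i}-E_{\omega+e_j}+E_\omega\big)f,\qquad u^{ij}_{t,t'}:=E_\omega f.
\end{equation}
Set both functions equal to $0$ for the indices that do not correspond to a swap. For each $i<j$ we obtain a Haar system in the variables $\{i,j\}$.

\begin{lemma}\label{l:height}
We have
$$
\sum_{i<j}\sum_{t,t'}\int_{\{u^{ij}_{t,t'}\le2\}}\big(h^{ij}_{t,t'}\big)^2\le C\int\Phi_1(f).
$$
\end{lemma}

\begin{proof}
For $\theta\in\{1,2\}$ set
$$
\cE_\theta(\mu):=\int(\theta+E_\mu f)\log\Big(1+\frac{E_\mu f}\theta\Big).
$$
By Jensen's inequality, $\cE_\theta$ is nondecreasing in each coordinate of $\mu$, and $0\le\cE_\theta\le C\int\Phi_1(f)$. Suppose that a word $\sigma$ visits $\mu^0,\mu^1,\dots$, in this order, and that its $r$-th letter has colour $i_r$. We define the \emph{height} of $\sigma$ by
$$
\cH_\theta(\sigma):=\sum_{r\ge1}i_r\,\big[\cE_\theta(\mu^r)-\cE_\theta(\mu^{r-1})\big].
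$$
Then $0\le\cH_\theta(\sigma)\le C\int\Phi_1(f)$. The swap in \eqref{f:rhombus} affects only two terms, and it lowers the height by $(j-i)\,\cI_\theta$, where
$$
\cI_\theta:=\cE_\theta(\omega+e_i+e_j)-\cE_\theta(\omega+e_i)-\cE_\theta(\omega+e_j)+\cE_\theta(\omega).
$$
We claim that $\cI_\theta\ge0$, and that the functions $h$ and $u$ in \eqref{f:rhombus} satisfy
\begin{equation}\label{f:claim}
\int_{\{u\le2\}}h^2\le C\,(\cI_1+\cI_2).
\end{equation}
The lemma follows from the claim by summing over the swaps, for the sum of the $\cI_\theta$ is at most $\cH_\theta(\sigma_0)-\cH_\theta(\sigma_q)$.

To prove the claim, fix a box $R$ of generation $\omega$, and bisect it in the variables $x_i$ and $x_j$. Label the four quarters by signs $\varepsilon,\varepsilon'$. The values of $E_{\omega+e_i+e_j}f$ on the quarters can be written as $u+\varepsilon p+\varepsilon'p'+\varepsilon\varepsilon'\rho$, and $|h|=|\rho|$ on $R$. Put $U_\theta:=\theta+u$, and consider the probability distribution
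$$
\pi(\varepsilon,\varepsilon'):=\frac{U_\theta+\varepsilon p+\varepsilon'p'+\varepsilon\varepsilon'\rho}{4U_\theta},
$$
with marginals $\pi_1$ and $\pi_2$. The contribution of $R$ to $\cI_\theta$ is
$$
|R|\,U_\theta\sum_{\varepsilon,\varepsilon'}\pi(\varepsilon,\varepsilon')\log\frac{\pi(\varepsilon,\varepsilon')}{\pi_1(\varepsilon)\,\pi_2(\varepsilon')}.
$$
By Pinsker's inequality \cite[Lemma~11.6.1]{CT}, the last sum is at least $\frac12\|\pi-\pi_1\otimes\pi_2\|_1^2$. This norm dominates the absolute value of the covariance of $\varepsilon$ and $\varepsilon'$, which is $\rho/U_\theta-pp'/U_\theta^2$. Thus the contribution of $R$ is at least
$$
|R|\,\frac{(U_\theta\rho-pp')^2}{2U_\theta^3}.
$$
In particular $\cI_\theta\ge0$. Finally, $\rho=(U_2\rho-pp')-(U_1\rho-pp')$, and $U_\theta\le4$ if $u\le2$. Summing over the boxes on which $u\le2$ gives \eqref{f:claim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:two}]
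Denote by $N$ the maximum of $E_\mu f$ over the points visited by $\sigma_0,\dots,\sigma_q$, and by $N'$ the maximum over those visited by $\sigma_0$. Then $N_\Lambda f\le N$ and $u^{ij}_{t,t'}\le N$. By Doob's inequality, $|\{N'>\alpha\}|\le\alpha^{-1}\int f$.

For a word $\sigma$ and a letter $b$ of colour $i$, set $\delta^\sigma_b:=(E_{\omega+e_i}-E_\omega)f$, where $S(\omega)$ is the set of the letters that precede $b$ in $\sigma$. The swap in \eqref{f:rhombus} adds $h^{ij}_{t,t'}$ to $\delta_b$, subtracts it from $\delta_{b'}$, and leaves the other differences unchanged.

Suppose that $\sigma_r$ visits $\mu$, and write $T^\sigma:=\sum_{b\in S(\mu)}\delta^\sigma_b$. Then
$$
T^{\sigma_r}=E_\mu f-E_{(-K,\dots,-K)}f.
$$
On the other hand $|T^{\sigma_0}|\le dN'$, because the terms of each colour telescope. A swap of $b$ and $b'$, with colours $i<j$, changes $T^\sigma$ only if exactly one of them is in $S(\mu)$. If that letter is $b$, then $b$ still precedes $b'$ in $\sigma_r$, so the swap is not among the first $r$. If it is $b'$, then $b'$ precedes $b$ in $\sigma_r$, so the swap is among the first $r$. Hence
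$$
T^{\sigma_r}=T^{\sigma_0}-\sum_{i<j}\ \sum_{t\ge\mu_i,\ t'<\mu_j}h^{ij}_{t,t'},
$$
and consequently $N\le(d+1)N'+\sum_{i<j}(h^{ij})^*$.

Lemmas~\ref{l:truncation} and~\ref{l:height} now yield $|\{1<N\le2\}|\le C\int\Phi_1(f)$. We apply this to $2^{-s}f$ for $s=0,1,2,\dots$ and add, using that $\Phi_1(2^{-s}f)\le2^{-s}\Phi_1(f)$. This gives \eqref{f:dyadic}.
\end{proof}

\section{A variant of C\'ordoba's condition}\label{s:variant}

In Section~\ref{s:one} the complement of $P$ was a single index, which provided the order in which the boxes were selected. We now allow any $P$. This covers, for instance, the boxes whose sides satisfy a relation $\varphi(s_1,\dots,s_r)=\psi(s_{r+1},\dots,s_d)$, with $\varphi$ and $\psi$ strictly increasing in each variable. By Propositions~\ref{p:monomials} and~\ref{p:reduction}, the next result also proves Theorem~\ref{t:main}~(iii).

\begin{theorem}\label{t:variant}
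If a finite set $\Lambda\subset\Z^d$ satisfies $(A_P)$ for some $P$, then \eqref{f:dyadic} holds with $m=d-2$.
\end{theorem}

\begin{proof}
Denote by $Q$ the complement of $P$. For $\mu$ in $\Z^d$ consider the opposite orthants
\begin{align*}
\cO^+(\mu)&:=\{\zeta\in\Z^d:\zeta_i\ge\mu_i\text{ for }i\in P,\ \zeta_j<\mu_j\text{ for }j\in Q\},\\
\cO^-(\mu)&:=\{\zeta\in\Z^d:\zeta_i<\mu_i\text{ for }i\in P,\ \zeta_j\ge\mu_j\text{ for }j\in Q\}.
\end{align*}
Set $D:=\bigcup_{\lambda\in\Lambda}\cO^+(\lambda)$. A point of $D$ remains in $D$ if we increase its coordinates in $P$ or decrease its coordinates in $Q$. Define
$$
\overline\Lambda:=\{\mu\in\Z^d:\cO^+(\mu)\subset D,\ \cO^-(\mu)\cap D=\emptyset\}.
$$
By $(A_P)$, the sets $\cO^+(\lambda)$ and $\cO^-(\lambda')$ are disjoint for all $\lambda,\lambda'$ in $\Lambda$. Hence $\Lambda\subset\overline\Lambda$. Write $I_l:=\{1,\dots,d\}\setminus\{l\}$, and set
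$$
N:=\max\Big(\sup_{\mu\in\overline\Lambda}E_\mu f,\ \sup_{l,\xi}E^{I_l}_\xi f\Big),
\qquad F:=\sum_{\zeta\in D}\Delta_\zeta f.
$$
If $\mu\in\overline\Lambda$, then
$$
\prod_{i\in P}E^i_{\mu_i}\prod_{j\in Q}(\Id-E^j_{\mu_j})\,F=0,\qquad
\prod_{i\in P}(\Id-E^i_{\mu_i})\prod_{j\in Q}E^j_{\mu_j}\,(f-F)=0.
$$
By expanding these products we obtain
\begin{equation}\label{f:lower2}
E_\mu f\le\sum_{J\subsetneq\{1,\dots,d\}}\big(|E^J_\mu F|+|E^J_\mu(f-F)|\big).
\end{equation}

Fix $l$, and write $I$ for $I_l$. For $\xi$ in $\Z^I$, denote by $(\xi,t)$ the vector obtained by inserting $t$ in position $l$. The set $\{t:(\xi,t)\in D\}$ has the form $\{t\ge\tau\}$ if $l\in P$, and $\{t<\tau\}$ if $l\in Q$, where $\tau=\tau(\xi)\in\Z\cup\{\pm\infty\}$. Define
$$
h_\xi:=E^l_{\tau(\xi)}\Delta^I_\xi f,\qquad u_\xi:=E^l_{\tau(\xi)}E^I_\xi f.
$$
Then $\Delta^I_\xi F$ and $\Delta^I_\xi(f-F)$ are equal, in some order, to $h_\xi$ and $\Delta^I_\xi f-h_\xi$. If $\tau$ is finite, then exactly one of $(\xi,\tau-1)$ and $(\xi,\tau)$ is in $D$. The monotonicity of $D$, applied to these two points, shows that $(\xi,\tau)\in\overline\Lambda$. Thus $u_\xi\le N$, and this is clear also when $\tau$ is infinite.

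By \eqref{f:lower2}, the $2d$ Haar systems $(h_\xi,u_\xi)$ and $(\Delta^I_\xi f,E^I_\xi f)$ satisfy the hypotheses of Lemma~\ref{l:truncation} with $N_0=0$. The systems of the second kind are given by the same formulae as those of the first, with $\tau\equiv+\infty$, so we may treat them together.

Choose $j$ in $Q$ if $l\in P$, and in $P$ if $l\in Q$. Set $J:=I\setminus\{j\}$, which has $d-2$ elements. By the monotonicity of $D$, the number $\tau(\xi)$ is nondecreasing in $\xi_j$. For each $\xi'$ in $\Z^J$ apply Proposition~\ref{p:weighted}~(i), with $a=0$, $g=\Delta^J_{\xi'}f$ and $w=E^J_{\xi'}f$. Then use part (ii) of the same proposition. We obtain
$$
\sum_{\xi\in\Z^I}\int_{\{u_\xi\le2\}}h_\xi^2
\le C\sum_{\xi\in\Z^I}\int\frac{h_\xi^2}{v_{-1}(u_\xi)}
\le C\sum_{\xi'\in\Z^J}\int\frac{(\Delta^J_{\xi'}f)^2}{v_0(E^J_{\xi'}f)}
\le C\int\Phi_{d-2}(f).
$$
By Lemma~\ref{l:truncation}, $|\{1<N\le2\}|\le C\int\Phi_{d-2}(f)$. Applying this to $2^{-s}f$ and summing over $s\ge0$ completes the proof.
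\end{proof}

\end{document}
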